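# Reflection, Pinning and Transmission of Nonlinear Schrödinger Solitons at a Weak Potential Wall

Claude

*Autonomous unpublished manuscript*

**abstract**

The scattering of a slow soliton of the cubic nonlinear Schrödinger equation by a weak wall is analyzed for all time. We prove that there is exactly one critical velocity $v_c$. The soliton is reflected below it, transmitted above it, and pinned forever at it. The critical kinetic energy is at least the energy of the standing wave on top of the wall, and exceeds that energy by at most $\exp[-(\pi/2-o(1))A/v_c]$, where $A$ is the amplitude. This determines the threshold to all orders in the height of the wall. The variational formula of Sakaguchi and Tamura is the first term.

keywords: soliton, nonlinear Schrödinger equation, critical velocity, exponentially small radiation

&nbsp;

A soliton of the nonlinear Schrödinger equation, such as a light pulse in a fiber or a matter wave in a condensate, meets a weak obstacle almost as a particle does. Sakaguchi and Tamura [1] observed numerically that a soliton of amplitude $A$ switches abruptly from reflection to transmission at a rectangular wall of small height $U_0$ and width $d$. A variational ansatz gave them the critical kinetic energy $E_c\approx U_0\tanh(Ad/2)$.

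Several rigorous results have appeared since. Fast solitons were treated in [2]. For a delta potential of small strength $q$, Holmer and Zworski [3] justified the effective Newton equation up to times of order $(|q|+v^2)^{-1/2}\log(1/|q|)$. For a smooth potential of size $\epsilon$ in three dimensions, Bambusi and Maspero [4] showed that the mechanical energy changes by $O(\epsilon^{3/2})$ over times $\epsilon^{-r}$, for any $r$. Results for infinite times concern weakly interacting solitons [5], special escaping solutions [6], and the confinement of sufficiently slow solitons to one side of a repulsive potential [7]. In the physics literature, critical speeds have been estimated from the energy of a stationary state [8]. Exponentially small effects have been controlled in a finite-dimensional kink model [9] and in abstract slow-fast Hamiltonian systems [10]. To our knowledge, it has not been shown that the transition seen in [1] occurs at a single velocity, nor has it been located rigorously beyond the leading order. In this paper we do both.

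We scale the amplitude to $A=1$ and write the equation as
$$i\phi_t=-\tfrac12\phi_{xx}-|\phi|^2\phi+\varepsilon^2V(x)\phi. \tag{1}$$
The wall is any fixed superposition
$$V=\int V_b\,d\mu(b),\qquad V_b=\frac{\mathbf 1_{[-b,b]}}{2\tanh b}\ \ (b>0),\qquad V_0=\delta(x), \tag{2}$$
where $\mu$ is a probability measure with compact support in $[0,\infty)$. Up to normalization, this covers every even, integrable, compactly supported wall that decreases with $|x|$, as well as the delta barrier. The effective potential is $\varepsilon^2W$, where
$$W(\xi)=\frac12\int V(x)\operatorname{sech}^2(x-\xi)\,dx=\frac12\int\frac{\cosh^2b}{\sinh^2\xi+\cosh^2b}\,d\mu(b). \tag{3}$$
It has a single maximum $W(0)=1/2$, with $W''(0)=-\lambda^2$ and $\lambda^2=\int\operatorname{sech}^2b\,d\mu$. Thus $\varepsilon$ is the critical velocity predicted by the variational method.

Throughout, $\|\cdot\|$ is the $H^1(\mathbb R)$ norm and $\langle f,g\rangle=\operatorname{Re}\int f\bar g$. Constants $C$ may depend on $V$ and on auxiliary exponents, but not on $\varepsilon$, $v$ or $t$. Equation (1) is globally well posed in $H^1$ [11]. It conserves the mass $\int|\phi|^2$ and
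$$\mathcal E(\phi)=\frac16+\frac12\int\Big(\frac12|\phi_x|^2-\frac12|\phi|^4+\varepsilon^2V|\phi|^2\Big)dx. \tag{4}$$
Put $S_{\xi,p}=e^{ip(x-\xi)}\operatorname{sech}(x-\xi)$. An *incoming soliton* of velocity $v>0$ is a solution such that
$$\|\phi(t)-e^{i(1+v^2)t/2}S_{vt,v}\|\to0\qquad(t\to-\infty).$$
It has mass $2$ and $\mathcal E=v^2/2$.

Let $Q=\operatorname{sech}x$ and $Q_1=(xQ)'$. The operator $L_+=-\frac12\partial_x^2+\frac12-3Q^2$ is invertible on even functions, with $L_+Q_1=-Q$ and $\langle Q_1,Q\rangle=1$. The implicit function theorem therefore gives a unique standing wave $e^{i\omega_*t}\Phi$ of eq. (1) with $\Phi$ real, even, of mass $2$ and near $Q$. Both $\Phi$ and its energy $E_*=\mathcal E(\Phi)$ are analytic in $\varepsilon^2$.

**Theorem.** *There is $v_0>0$ such that the following holds for all small $\varepsilon$. Incoming solitons exist for every $0<v\le v_0$. Each has the form $e^{i\theta(t)}(S_{\xi(t),p(t)}+w(t))$, with $|p|+\|w\|\le Cv$ for all $t\in\mathbb R$. There is a number $v_c=\varepsilon(1+o(1))$ with these properties.*

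*(i) If $v<v_c$, then $\xi(t)\le-vt/4+O(1)$ as $t\to+\infty$.*

*(ii) If $v>v_c$, then $\xi(t)\ge vt/4-O(1)$ as $t\to+\infty$.*

*(iii) If $v=v_c$, the incoming soliton is unique, and $\inf_\theta\|\phi(t)-e^{i\theta}\Phi\|\le C\varepsilon^2$ for all large $t$.*

*(iv) For every $\eta>0$ and all sufficiently small $\varepsilon$,*
$$0\le\frac{v_c^2}{2}-E_*\le\exp\Big(-\frac{\pi/2-\eta}{\varepsilon}\Big). \tag{5}$$

The transmitted fraction of the mass thus jumps at $v_c$ from $O(v^2)$ to $1-O(v^2)$. The exponent in eq. (5) does not depend on the shape of the wall.

We compute $E_*$ at the end of the paper. After the amplitude is restored, $E_c=v_c^2/2$ for the barrier $q\delta(x)$ satisfies
$$0\le E_c-\tfrac12q(A-q)\le A^2\exp\big[-(\pi/2-o(1))\sqrt{A/q}\,\big]. \tag{6}$$
For the rectangular wall with $A$ and $d$ fixed, put $b=Ad/2$, $T=\tanh b$ and $I=T+b(1-T^2)$. Then
$$E_c=U_0T+\frac{U_0^2}{A^2}\Big\{\frac{I(1-I)}2+\frac{1-T^2}{4}\big[b(3T^2-1)-3T\big]\Big\}+O(U_0^3), \tag{7}$$
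and the expression in braces is negative.

The proof has four parts. We first obtain a Newton equation that is valid for all time. It shows that every soliton is reflected, transmitted or pinned. A comparison estimate then shows that only one velocity is pinned. Lastly we compare the pinned soliton with an exponentially accurate approximate solution.

&nbsp;

Firstly, we separate the soliton from the radiation, by the symplectic decomposition used in [3]. For $\sigma=(\xi,p)$, write $S=S_\sigma$, $y=x-\xi$, $\omega=(1+p^2)/2$, and
$$e_1=-S_x,\quad e_2=iyS,\quad e_3=iS,\quad e_4=(1-y\tanh y)S,\qquad\beta_j(z)=\langle z,ie_j\rangle,$$
$$Bz=-2|S|^2z-S^2\bar z,\qquad L=-\tfrac12\partial_x^2+\omega+B,\qquad K=L+\varepsilon^2V.$$
Let $P$ be the projection onto the span of the $e_j$ determined by $\beta(Pz)=\beta(z)$. Differentiating the soliton equation with respect to position, velocity, phase and amplitude gives
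$$(L+ip\partial_x)(e_1,e_2,e_3,e_4)=(0,\ ie_1+ipe_3,\ 0,\ ie_3). \tag{8}$$
We use three known facts.

* A function of mass $2$ whose energy (4) with $\varepsilon=0$ is small lies close in $H^1$ to some $e^{i\theta}S_{\xi,0}$ [12].
* For $p=0$, the spectrum of the real-linear operator $-iL$ is $\{0\}\cup\{i\nu:\nu\in\mathbb R,\ |\nu|\ge1/2\}$, and $P$ is the spectral projection for $0$ [13, 14].
* For $p=0$ [15], and hence for small $p$,
$$\langle Lz,z\rangle\ge C^{-1}\|z\|^2-C(\beta_2^2+\beta_3^2+\beta_4^2). \tag{9}$$

Consider a solution of mass $2$ with $\mathcal E\le v^2\le v_0^2$. Since $V\ge0$, the first fact and the implicit function theorem give, for all $t$,
$$\phi=e^{i\theta}(S+w),\qquad\beta_1(w)=\beta_2(w)=\beta_4(w)=0,\qquad\beta_3(w)=\tfrac12\|w\|_{L^2}^2. \tag{10}$$
The last relation expresses the value of the mass. Expansion of the energy gives
$$\mathcal E=\tfrac12p^2+\varepsilon^2W(\xi)+\tfrac12\langle Kw,w\rangle+\varepsilon^2\langle VS,w\rangle+O(\|w\|^3). \tag{11}$$
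The part independent of $\varepsilon$ is at most $v^2$, so $|p|+\|w\|\le Cv$ by eq. (9). Also $\varepsilon^2W\le\mathcal E+C\varepsilon^4e^{-2|\xi|}$, and $W\asymp e^{-2|\xi|}$. Hence
$$k:=\varepsilon e^{-|\xi|}/v\le C.$$

Put $\gamma=(\dot\xi-p,\ \dot p,\ \dot\theta-\omega)$ and $\mathcal N=|S|^2S-|S+w|^2(S+w)-Bw$. Equation (1) becomes
$$w_t=-i\big(Kw+\gamma_3w+\varepsilon^2VS+\mathcal N\big)-\sum_{m=1}^3\gamma_me_m. \tag{12}$$
Differentiating the three constraints in eq. (10) and using eq. (8), we obtain
$$\left[\begin{pmatrix}0&-1&0\\1&0&0\\p&0&-1\end{pmatrix}+M(w)\right]\gamma=\Big(\langle\varepsilon^2V(S+w)+\mathcal N,e_j\rangle\Big)_{j=1,2,4}+\frac{\|w\|_{L^2}^2}{2}\begin{pmatrix}0\\p\\1\end{pmatrix}. \tag{13}$$
The entries of $M(w)$ are scalar products of $w$ with the $e_j$ and their parameter derivatives. Now $\langle VS,e_1\rangle=W'$ and $\langle VS,e_2\rangle=0$. With $\ell=e^{-|\xi|/2}$, it follows that
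$$\dot\xi=p+g_1,\qquad\dot p=-\varepsilon^2W'(\xi)+g_2,\qquad|g_j|\le C(\varepsilon^2\ell\|w\|+\|w\|^2), \tag{14}$$
and $|\gamma_3|\le C(\varepsilon^2\ell+\|w\|^2)$.

The error $g_2$ need not be integrable in time. We therefore also measure the velocity by the Zakharov–Shabat eigenvalue [16], as in soliton perturbation theory [17].

**Lemma 1.** *There is a continuous functional $\tilde p$ of $\phi$ such that*
$$\tilde p=p+O(\|w\|^2),\qquad\big|\dot{\tilde p}+\varepsilon^2W'(\xi)\big|\le C\varepsilon^2\|w\|e^{-(1-Cv)|\xi|}. \tag{15}$$

*Proof.* Consider the eigenvalue problem
$$\psi_1'=-i\zeta\psi_1+\phi\psi_2,\qquad\psi_2'=i\zeta\psi_2-\bar\phi\psi_1.$$
The phase of $\phi$ can be removed by a constant gauge transformation. For $\phi=S$ there is the isolated simple eigenvalue $\zeta=(i-p)/2$, with eigenfunction
$$\psi^0=\tfrac{i}{\sqrt2}\operatorname{sech}y\,\big(e^{(ip-1)y/2},-e^{(1-ip)y/2}\big).$$
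Analytic perturbation theory gives $\zeta(\phi)$ and $\psi$, normalized by $\int\psi_1\psi_2=1$, with $\|\psi-\psi^0\|\le C\|w\|$. The adjoint eigenfunction is $(\psi_2,\psi_1)$, so
$$d\zeta[z]=-\tfrac i2\int(z\psi_2^2+\bar z\psi_1^2).$$
Set $\tilde p=-2\operatorname{Re}\zeta$. At $\phi=S$ its differential is $\beta_1+p\beta_3$, and eq. (10) gives the first claim.

The differential $d\zeta$ vanishes on the vector field of eq. (1) with $\varepsilon=0$ [16]. This extends to $\phi\in H^1$ by density. Since $\psi_j^2\in H^1$ depends continuously on $\phi$, the chain rule applies to $\phi\in C(H^1)\cap C^1(H^{-1})$. It gives the exact law
$$\dot{\tilde p}=\varepsilon^2\operatorname{Re}\int V(\phi\psi_2^2-\bar\phi\psi_1^2)=\varepsilon^2\operatorname{Re}\int V(\psi_1\psi_2)'.$$
For $w=0$ the right side is $-\varepsilon^2W'$.

The integral form of the eigenvalue problem yields
$$|\psi(x)|\le Ce^{-\operatorname{Im}\zeta\,|y|}+C\|w\|\int e^{-\operatorname{Im}\zeta\,|x-x'|}|\psi(x')|\,dx'.$$
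If $C_1$ is large, the last operator has norm at most $1/2$ both on $L^\infty$ and on $L^\infty$ with weight $e^{(\operatorname{Im}\zeta-C_1v)|y|}$. Iteration gives $|\psi|^2\le Ce^{-(1-Cv)|y|}$. The error in $\dot{\tilde p}$ is at most
$$C\varepsilon^2\int V\big(|w||\psi|^2+|S||\psi-\psi^0|\big),$$
which proves eq. (15). ∎

Define the mechanical energy $h=\tilde p^2/2+\varepsilon^2W(\xi)$. Equations (9) and (11) give
$$\|w\|^2\le C|\mathcal E-h|+C\varepsilon^4e^{-2|\xi|}. \tag{16}$$

&nbsp;

Secondly, we classify the motions. Put $\Pi=\tilde p/v$ and $U=(\varepsilon/v)^2W$. Since $e^{Cv|\xi|}\le(vk)^{-Cv}\le Ck^{-1/2}$, eqs. (14) and (15) give, for all time,
$$\frac{d\xi}{d(vt)}=\Pi+O(v+\varepsilon^2),\qquad\frac{d\Pi}{d(vt)}=-U'(\xi)+O(\varepsilon k^{1/2}),\qquad|U'|\le Ck^2. \tag{17}$$
Fix a small constant $k_0$. While $k\le k_0$ and $\xi$ moves monotonically with speed at least $v/4$, the total change of $\Pi$ is $O(k_0^{1/2})$. A continuity argument gives two consequences.

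* Suppose the *exit condition* $k<k_0$, $\operatorname{sgn}(\xi)\Pi>1/2$ holds at some time. Then $\operatorname{sgn}(\xi)\dot\xi\ge v/4$ ever after. We call the soliton *reflected* or *transmitted* according to the sign of $\xi$. We call it *pinned* if the exit condition never holds.
* An incoming soliton has $\dot\xi\ge v/2$ during its *approach*, by which we mean the initial time interval on which $\xi<0$ and $k<k_0$. If $v>\varepsilon/k_0$, then $k<k_0$ always, and the soliton is transmitted.

**Lemma 2.** *Incoming solitons exist for $0<v\le v_0$. During the approach,*
$$\|w\|\le C\varepsilon^2\ell,\qquad|p-v|+|\xi-vt|+|\theta-\tfrac12(1+v^2)t|\le C(\varepsilon/v)^2\ell. \tag{18}$$

*Proof.* Equations (14) and (15), with $k\le C$, give $|\dot h|\le C\varepsilon^2v\ell\|w\|$. Initially $h=\mathcal E$, and $\int_{-\infty}^t\ell\,dt'\le C\ell/v$. Hence
$$|\mathcal E-h(t)|\le C\varepsilon^2\ell\sup_{t'\le t}\|w(t')\|.$$
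Equation (16) gives the first bound. The others follow by integrating eq. (14) and the bound on $\gamma_3$.

For existence we use the compactness method of [18]. Let $\phi_n$ coincide with the free soliton at time $t_n$, where $t_n\to-\infty$. The same proof gives eq. (18) for $\phi_n$. Thus $\phi_n$ is within $C_{v,\varepsilon}e^{vt/2}$ of the free soliton on $[t_n,t_*]$, with $t_*$ independent of $n$. The sequence is bounded in $L^\infty H^1\cap W^{1,\infty}H^{-1}$, so a subsequence converges locally uniformly to a weak solution with the same bound. Weak solutions in $L^\infty H^1$ are unique, by the $L^2$ estimate for differences. The limit is therefore an incoming soliton. ∎

From now on $\tau=\varepsilon t$. Let $\xi_0(\tau)<0$ be the separatrix, defined by $\xi_0'=\sqrt{1-2W(\xi_0)}$ and $\xi_0(0)=-1$. Its velocity $u=\xi_0'$ satisfies $u\asymp\min(1,e^{-\lambda\tau})$ and $|u'|\le Cu$.

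**Lemma 3.** *For small $\varepsilon$, incoming solitons are reflected if $v\le\varepsilon/2$ and transmitted if $2\varepsilon\le v\le v_0$. A pinned soliton has $v=\varepsilon(1+o(1))$. After a translation of time such that $\xi(0)=-1$, it satisfies $\xi-\xi_0=o(1)$ uniformly on each half-line $\tau\ge-T$. Moreover $\|w\|\le C\varepsilon^2\ell$ for all $t$, and $|\xi|+|p|\le C\varepsilon^2$ for large $t$.*

*Proof.* Take any sequence with $\varepsilon\to0$ and $v\le\varepsilon/k_0$. We may assume that $v/\varepsilon$ converges. Place the origin of time at the end of the approach. By eq. (17), $\Pi^2/2+U=1/2+O(v+\varepsilon)$ at that time.

A subsequence of the trajectories converges on compact intervals of $vt$ to a Newton trajectory of energy $1/2$. Its potential is $W/\lim(v/\varepsilon)^2$. If $v/\varepsilon\to0$, we first translate $\xi$ by $\log(v/\varepsilon)$, and the potential is a positive multiple of $e^{2\xi}$. The limit meets the exit condition on the left if $\lim v/\varepsilon<1$, and on the right if $\lim v/\varepsilon>1$. The condition is open, so the solitons meet it too.

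Pinned solitons therefore have $v/\varepsilon\to1$ and converge to the separatrix on compact intervals. Suppose that, after coming close to the saddle $(\xi,\Pi)=(0,0)$, they return to a small fixed distance from it. Recenter time at the first return. The limit stays near the saddle for all negative times, so it is an outgoing separatrix and meets the exit condition. This is a contradiction, and uniform convergence follows.

It remains to bound $w$. Put $N=\varepsilon^2+\sup_t\|w\|\le C\varepsilon$ and $\Delta=|\xi|+|\tilde p|/\varepsilon$. In the time $\tau$, the pair $(\xi,\tilde p/\varepsilon)$ solves Newton's equations for $W$ with errors $O(N)$, and it stays near the hyperbolic point. Variation of constants, with the unstable component integrated from $+\infty$, gives
$$\Delta\le C(e^{-\lambda\tau/2}+N)\qquad(\tau\ge0).$$
After the approach, eqs. (14) and (15) give $|dh/d\tau|\le C\varepsilon^2N\Delta$. So $|\mathcal E-h|\le C\varepsilon^2N$ up to the time $(2/\lambda)\log(1/N)$. From that time on, $|h-\varepsilon^2/2|\le C\varepsilon^2\Delta^2\le C\varepsilon^2N^2$. Thus $|\mathcal E-h|\le C\varepsilon^2N$ always, and eq. (16) gives $N\le C\varepsilon^2$. Together with eq. (18), this proves the remaining claims. ∎

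&nbsp;

Thirdly, we compare two solutions. The source $VS$ in eq. (12) is not in $H^1$, so we change the unknown to
$$r=w+\chi,\qquad\chi=\varepsilon^2\big(-\tfrac12\partial_x^2+\varepsilon^2V+1\big)^{-1}VS.$$
By eq. (10), $Pw=\frac12\|w\|_{L^2}^2(pe_2-e_4)$. Subtracting and adding $Pr$, we find
$$\dot\xi=p+g_1,\qquad\dot p=-\varepsilon^2W'(\xi)+g_2,\qquad\dot r=\mathcal A_\sigma r+G, \tag{19}$$
where $\mathcal A_\sigma=-iK-P$ and
$$G=-i\big[(1-\omega-B)\chi+\gamma_3w+\mathcal N\big]-\sum_{m=1}^3\gamma_me_m+(p+\gamma_1)\partial_\xi\chi+\gamma_2\partial_p\chi+P\chi+\tfrac12\|w\|_{L^2}^2(pe_2-e_4).$$
We let eq. (13), with $w=r-\chi$, define $\gamma$, $g$ and $G$ for all small $p$ and $r$. No constraint is then imposed in the system (19). The standing wave $\Phi$ has $\xi=p=0$ by symmetry, and it gives an equilibrium $(0,0,r_*)$ with $\|r_*\|\le C\varepsilon^2$.

We shall also need complex arguments. For this we write functions as pairs of real functions, treat multiplication by $i$ as a real matrix, and complexify. For any $\rho<\pi/2$, the maps $g$ and $G$ are holomorphic for $|\operatorname{Im}\xi|\le\rho$ and small $p,r$, and $G$ takes values in $H^1$.

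Put $\ell=e^{-|\operatorname{Re}\xi|/2}$ and $n=\varepsilon^2\ell+\|r\|$. The function $\chi$ and all scalar products containing $\varepsilon^2V$ carry a factor $\varepsilon^2\ell$. The remaining terms are at least quadratic in $w$. Hence
$$|g|+|\partial_\sigma g|\le Cn^2,\qquad\|\partial_rg\|+\|G\|+\|\partial_\sigma G\|+\|\partial_rG\|\le Cn. \tag{20}$$
Also, $\mathcal A_\sigma-\mathcal A_{\sigma'}$ is bounded on $H^1$ by $C\min(1,|\sigma-\sigma'|)$.

**Lemma 4.** *Let $\sigma(t)$ be real, with $|p|\le C\varepsilon$ and $|\dot\xi-p|+|\dot p|\le C\varepsilon^2$. There are norms $|\cdot|_t$, uniformly equivalent to $\|\cdot\|$, such that solutions of $\dot z=\mathcal A_\sigma z+F$ with $F\in C(H^1)$ satisfy*
$$\tfrac{d}{dt}|z|_t\le C\varepsilon^2|z|_t+C\|F\|.$$

*Proof.* Let $D=\partial_x(1-\varepsilon^2\partial_x^2)^{-1}$. Then
$$\|Dz\|_{L^2}\le\|z\|,\qquad\|Dz\|\le\varepsilon^{-1}\|z\|,\qquad\|(D-\partial_x)z\|_{H^{-1}}\le\varepsilon\|z\|.$$
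Put $\mathcal Q=\langle(K+ipD)z,z\rangle$. We differentiate it, as is justified by the usual resolvent regularization:
$$\dot{\mathcal Q}=\langle(\dot K+i\dot pD)z,z\rangle-2p\langle Dz,Kz\rangle+2\langle(K+ipD)z,F-Pz\rangle.$$
Here $\dot K=-pB_x+O(\varepsilon^2)$, where $B_x$ is obtained by differentiating the coefficients of $B$.

In $\langle Dz,Kz\rangle$, the constant coefficient part vanishes. The potential contributes $O(\varepsilon\|z\|^2)$, and $B$ contributes $-\frac12\langle B_xz,z\rangle+O(\varepsilon\|z\|^2)$. Thus the terms containing $B_x$ cancel in $\dot{\mathcal Q}$. By eq. (8), the term containing $Pz$ is $O(|\beta|^2+\varepsilon^2\|z\|^2)$. Therefore
$$\dot{\mathcal Q}\le C\big(\varepsilon^2\|z\|^2+|\beta|^2+\|F\|\|z\|\big).$$
Equation (8) also gives
$$\dot\beta=-\beta-(0,\ \beta_1+p\beta_3,\ 0,\ \beta_3)+O(\varepsilon^2\|z\|+\|F\|).$$
Hence $\frac d{dt}|\beta|^2\le-\frac12|\beta|^2+C\|z\|(\varepsilon^2\|z\|+\|F\|)$. By eq. (9), we may take $|z|_t^2=\mathcal Q+C_1|\beta|^2$ with $C_1$ large. ∎

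Put $\Lambda(\tau)=\min(1,e^{\tau/8})$. We call a trajectory *admissible* if
$$|p|\le C\varepsilon,\qquad-C(1+|\tau|)\le\xi\le C+\min(0,\tau/4),\qquad\|r\|\le C\varepsilon^2\Lambda.$$
By Lemma 2, incoming solitons with $\varepsilon/2\le v\le2\varepsilon$ are admissible on a half-line $\tau\le\tau_1$, with $\tau_1$ independent of $\varepsilon$ and $v$. By Lemma 3, pinned solitons, with the time origin chosen there, are admissible for all $\tau$.

**Lemma 5.** *Fix $0<\alpha\le\min(1/16,\lambda/2)$, and let $\varepsilon$ be small.*

*(a) For $\varepsilon/2\le v\le2\varepsilon$ the incoming soliton is unique. Up to a phase, it depends continuously on $v$.*

*(b) Let $(\sigma_1,r_1)$ be a pinned soliton. Let $(\sigma_2,r_2)$ be an admissible trajectory with $\xi_2(0)=-1$, and with $\xi_2-\xi_0=o(1)$ uniformly on each half-line $\tau\ge-T$. Suppose it solves eq. (19), except for a continuous residual of norm at most $R_0\Lambda$ in the third equation. Then*
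$$|\sigma_1-\sigma_2|+\|r_1-r_2\|\le C\varepsilon^{-1}R_0e^{\alpha|\tau|}. \tag{21}$$

*Proof.* For two admissible trajectories, put
$$X=\xi_1-\xi_2,\qquad Y=(p_1-p_2)/\varepsilon,\qquad Z=\|r_1-r_2\|.$$
Let $N$ be the supremum of $e^{-\alpha|\tau|}(|X|+|Y|)$ over the interval considered. It is finite. By eq. (20), the difference $z=r_1-r_2$ solves $\dot z=\mathcal A_{\sigma_1}z+F$ with
$$\|F\|\le C\varepsilon^2\Lambda(|X|+|Y|+Z)+R_0\Lambda.$$
Apply Lemma 4 from $-\infty$. There is no boundary term, because $Z\le C\Lambda$. We get
$$Z(\tau)\le C\int_{-\infty}^\tau e^{C\varepsilon(\tau-\tau')}\Lambda(\tau')\big(\varepsilon Ne^{\alpha|\tau'|}+R_0/\varepsilon\big)\,d\tau'\le Ce^{\alpha|\tau|}(\varepsilon N+R_0/\varepsilon).$$
With primes denoting $d/d\tau$, eq. (20) now yields
$$|X'-Y|+|Y'+W'(\xi_1)-W'(\xi_2)|\le C\Lambda e^{\alpha|\tau|}(\varepsilon N+R_0/\varepsilon). \tag{22}$$

(a) Here $R_0=0$, and we work on $\tau\le\tau_1<0$. Put $\kappa_0=(v_1-v_2)/\varepsilon$. By eq. (18), $Y\to\kappa_0$ and $X-\kappa_0\tau\to0$ at $-\infty$. Since $|W''|\le C\Lambda$ between $\xi_1$ and $\xi_2$, eq. (22) gives $|X'-Y|+|Y'|\le CNe^{\tau/16}$. Integrating, we obtain
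$$N\le C|\kappa_0|+Ce^{\tau_1/16}N.$$
For $\tau_1$ sufficiently negative, this shows that $(\sigma,r)$ at time $\tau_1$ is Lipschitz in $v$. The phase is determined by $\gamma_3$ and the condition at $-\infty$. Well-posedness extends uniqueness and continuity to all times.

(b) We have
$$W'(\xi_1)-W'(\xi_2)=\big(W''(\xi_0)+o(1)\Lambda\big)X.$$
For $\tau\ge-T$ this follows from uniform convergence. For $\tau\le-T$ it follows from $|W''|\le C\Lambda^4$, with $T$ large. Thus
$$X'=Y+f_1,\qquad Y'=-W''(\xi_0)X+f_2,\qquad|f_j|\le\Gamma\Lambda e^{\alpha|\tau|},$$
where $\Gamma=o(1)N+CR_0/\varepsilon$.

The Wronskian $\mathcal W=uY-u'X$ tends to $0$ at $+\infty$, because $\alpha<\lambda$. It satisfies $\mathcal W'=uf_2-u'f_1$, so $|\mathcal W|\le C\Gamma ue^{\alpha|\tau|}$. We also have
$$(X/u)'=\mathcal W/u^2+f_1/u,\qquad X(0)=0,\qquad Y=(\mathcal W+u'X)/u.$$
These give $N\le C\Gamma$. Hence $N\le CR_0/\varepsilon$, and eq. (21) follows. ∎

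Parts (i)–(iii) of the theorem are now at hand. By Lemma 5(a), the reflected velocities and the transmitted velocities form disjoint relatively open subsets of $[\varepsilon/2,2\varepsilon]$. By Lemma 3, the first contains the left endpoint and the second contains the right endpoint. So some velocity $v_c$ is pinned. By Lemma 5(b) with $R_0=0$, any two pinned solitons have the same $p(-\infty)$, so $v_c$ is the only pinned velocity. Connectedness of the two remaining intervals and Lemma 3 give (i)–(iii).

The lower bound in eq. (5) also follows. A transmitted soliton has $\xi=0$ at some time, and we may take $\theta=0$ at that time. Then $\phi$ and $\Phi$ have the same values of $\xi$, mass and $\theta$. At $Q$, the differentials of these three functionals are nonzero multiples of $\beta_2$, $\beta_3$ and $\beta_4$. So these three components of $z=\phi-\Phi$ are $O((v+\varepsilon)\|z\|)$.

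The function $\Phi$ is a critical point of $\mathcal E+\frac12\omega_*\|\cdot\|_{L^2}^2$, and the Hessian there is within $O(\varepsilon^2)$ of $L$ at $\sigma=0$. Equation (9) therefore gives $\mathcal E(\phi)\ge E_*$ when $v\le2\varepsilon$. Letting $v\downarrow v_c$, we obtain $v_c^2/2\ge E_*$.

&nbsp;

Fourthly, we construct an approximate solution of eq. (19) that runs from a free soliton to $\Phi$. As in linear adiabatic theory [19], its accuracy is governed by the product of the spectral gap, here $1/2$, and the width of analyticity in time. The next lemma shows that this width is at least $\pi/2$ for every wall.

**Lemma 6.** *For $\rho<\pi/2$, the separatrix extends holomorphically to $\Sigma=\{|\operatorname{Im}s|<\rho\}$, with $\operatorname{Re}\xi_0<0$ and $|\operatorname{Im}\xi_0|\le\rho$. With $l=e^{\xi_0/2}$, we have on $\Sigma$*
$$|u|\asymp\min(1,|\xi_0|)\asymp\min(1,e^{-\lambda\operatorname{Re}s}),\qquad|l|\asymp\min(1,e^{\operatorname{Re}s/2}),\qquad|u'|\le C|ul|. \tag{23}$$

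*Proof.* Put $\sinh\xi_0=-e^{-\vartheta}$. By eq. (3), the separatrix equation becomes
$$\vartheta'=J(\vartheta),\qquad J(\vartheta)^2=\int\frac{1+e^{2\vartheta}}{1+e^{2\vartheta}\cosh^2b}\,d\mu(b).$$
For $0\le\operatorname{Im}\vartheta\le\rho$, the integrand has argument in $[-2\rho,0]$, and its modulus is bounded above and below. The same holds for the integral, since $2\rho<\pi$. Thus $J$ is holomorphic and bounded in the strip, with
$$\operatorname{Re}J\ge C^{-1},\qquad\operatorname{Im}J\cdot\operatorname{Im}\vartheta\le0.$$
Moreover, $J=1+O(e^{2\vartheta})$ at the left end of the strip, and $J=\lambda+O(e^{-2\vartheta})$ at the right end.

For very negative $\operatorname{Re}s$, the solution is holomorphic and equals $s+s_0+O(e^{2s})$ with $s_0$ real. Continue it along horizontal lines. Along each line $|\operatorname{Im}\vartheta|$ cannot increase. The solution therefore exists on all of $\Sigma$, with $|\operatorname{Im}\vartheta|\le|\operatorname{Im}s|$ and $\vartheta=\lambda s+O(1)$ on the right.

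The identity $\tan\arg\sinh(x+iy)=\coth x\tan y$, for $x>0$, shows that $|\operatorname{Im}\xi_0|\le|\operatorname{Im}\vartheta|$. Finally, eq. (23) follows from $u=J(1+e^{2\vartheta})^{-1/2}$ and $u'=-W'(\xi_0)$. ∎

Let $\mathcal X$ be the space of bounded holomorphic $H^1$-valued functions on $\Sigma$ that are real on the real axis. Its supremum norm is written $\|\cdot\|_{\mathcal X}$.

We replace $\varepsilon\partial_s$ by an operator whose frequencies stay inside the gap. Fix $0<\nu_0<\nu_1<\nu_2<1/2$. Choose a real odd function $m\in C_c^\infty(\mathbb R)$ with $|m|\le\nu_1$, and with $m(\nu)=\nu$ for $|\nu|\le\nu_0$. Define
$$\mathsf Df(s)=\int k_m(t)f(s-\varepsilon t)\,dt,\qquad\int k_m(t)e^{-i\nu t}\,dt=im(\nu).$$
The kernel $k_m$ is a real Schwartz function. Write $\mathcal A$ for multiplication by $\mathcal A_{\xi_0(s),0}$.

**Lemma 7.** *For small $\varepsilon$, the operator $\mathsf D-\mathcal A$ has an inverse that is bounded on $\mathcal X$ uniformly in $\varepsilon$. For $0<\rho'<\rho$ and real $s$,*
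$$\|(\varepsilon\partial_s-\mathsf D)f(s)\|\le C\varepsilon^{-1}e^{-\rho'\nu_0/\varepsilon}\|f\|_{\mathcal X}. \tag{24}$$

*Proof.* First let $\varepsilon=0$ and $|\nu|\le\nu_2$, with $\nu$ complex. The operator $\mathcal A_{\xi,0}-\nu:H^1\to H^{-1}$ is a compact perturbation of an invertible constant coefficient operator, and it is holomorphic in $\xi$ for $|\operatorname{Im}\xi|<\pi/2$. For real $\xi$ it is invertible, because the term $-P$ moves the eigenvalue $0$ to $-1$.

By the analytic Fredholm theorem, the exceptional values of $\xi$ form a discrete set. This set is invariant under real translations, so it is empty. By translation invariance and compactness, the inverse is uniformly bounded for $|\operatorname{Im}\xi|\le\rho$. The bound persists for small $\varepsilon$. Cauchy's inequality in $\nu$ then gives $\|\mathcal A^{-j}\|\le C\nu_2^{-j}$ on $\mathcal X$.

The $L^1$ norm of a kernel is bounded by a constant times the $H^1$ norm of its Fourier transform. Hence $\|\mathsf D^j\|\le Cj\nu_1^{j-1}$. Since $\mathcal A^{-1}$ is Lipschitz in $s$, the commutator $[\mathsf D,\mathcal A^{-1}]$ is $O(\varepsilon)$. Therefore
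$$\|(\mathcal A^{-1}\mathsf D)^j\|\le Cj\nu_1^{j-1}\nu_2^{-j}+C_j\varepsilon\le\tfrac12$$
for one large fixed $j$ and small $\varepsilon$. The required inverse is $-(1-\mathcal A^{-1}\mathsf D)^{-1}\mathcal A^{-1}$.

For eq. (24), we note that $(\varepsilon\partial_s-\mathsf D)f$ is obtained from $f(s+i\rho')+f(s-i\rho')$ by the Fourier multiplier
$$\frac{i(\nu-m(\nu))}{2\cosh(\rho'\nu/\varepsilon)},$$
where $\nu$ is dual to $s/\varepsilon$. This holds for decaying $f$ by shifting the contour, and for bounded $f$ by inserting a wide Gaussian factor and passing to the limit. The multiplier vanishes for $|\nu|\le\nu_0$, and its $H^1$ norm is at most $C\varepsilon^{-1}e^{-\rho'\nu_0/\varepsilon}$. ∎

**Lemma 8.** *Let $0<\kappa<\pi/4$. For small $\varepsilon$ there is a trajectory $(\sigma_2,r_2)$ as in Lemma 5(b), with $R_0=e^{-\kappa/\varepsilon}$, such that*
$$|\sigma_2|+\|r_2-r_*\|\le Ce^{-\lambda\tau/2}\qquad(\tau\ge0).$$

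*Proof.* Choose $\rho'$ and $\nu_0$ with $\rho'\nu_0>\kappa$. We use the position of the soliton as a clock and set
$$\xi=\xi_0(s),\qquad p=\varepsilon ua,\qquad r=l(r_*+uf),\qquad\frac{ds}{dt}=\varepsilon\hat a,\qquad\hat a=a+\frac{g_1}{\varepsilon u}. \tag{25}$$
The first equation of the system (19) then holds identically. The unknowns are $f\in\mathcal X$ and a bounded holomorphic scalar function $a$, real on the real axis. We work in the ball
$$\|a-1\|_\infty+\varepsilon^{-1}\|f\|_{\mathcal X}\le C_0\varepsilon.$$

In this ball $\|r\|\le C\varepsilon^2|l|$. Where $u$ is small, we also have $|\sigma|\le C|u|$ and $\|r-r_*\|\le C\varepsilon^2|u|$. Since $g$ vanishes at the equilibrium, eq. (20) gives
$$|g|\le C\varepsilon^4|ul|.$$
It also gives the Lipschitz constants $C\varepsilon^5|ul|$ in $a$ and $C\varepsilon^2|ul|$ in $f$. In particular, $\hat a=a+O(\varepsilon^3)$.

The second equation of the system (19) reads $\hat a(ua)'=u'+g_2/\varepsilon^2$. It follows by differentiation from
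$$a^2=1-\frac2{u^2}\int_s^{s+\infty}u\Big[\Big(\frac a{\hat a}-1\Big)u'+\frac{a\,g_2}{\hat a\,\varepsilon^2}\Big]ds', \tag{26}$$
where the path is horizontal. By eq. (23), $\int_s^{s+\infty}|u^2l|\le C|u(s)|^2$. The square root of the right side is therefore $1+O(\varepsilon^2)$, with Lipschitz constants $C\varepsilon^3$ in $a$ and $C$ in $f$.

Next we use $\mathcal A_{0,0}r_*+G(0,r_*)=0$. After division by $lu$, the third equation becomes $\varepsilon\hat af'=\mathcal Af+\mathcal R$, where
$$\mathcal R=(\mathcal A_\sigma-\mathcal A)f-\varepsilon\hat a\Big[\frac{r_*}2+\Big(\frac u2+\frac{u'}u\Big)f\Big]+\frac{l(\mathcal A_\sigma-\mathcal A_{0,0})r_*+G(\sigma,r)-lG(0,r_*)}{lu}.$$
The last numerator is $O(\varepsilon^2|l|)$ everywhere. Near the equilibrium it is $O(\varepsilon^2|u|)$, by the derivative bounds in eq. (20). Hence $\mathcal R=O(\varepsilon^2)$ in $\mathcal X$, with Lipschitz constants $C\varepsilon^3$ in $a$ and $C\varepsilon$ in $f$.

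We solve instead the equation $\hat a\mathsf Df=\mathcal Af+\mathcal R$, that is,
$$f=(\mathsf D-\mathcal A)^{-1}\big[\mathcal R+(1-\hat a)\mathsf Df\big]. \tag{27}$$
By Lemma 7, the right side has Lipschitz constants $C\varepsilon^2$ in $a$ and $C\varepsilon$ in $f$. So eqs. (26) and (27) define a map with Lipschitz constant $O(\varepsilon)$ in the norm of the ball. It moves the center $(1,0)$ by at most $C\varepsilon$, where this $C$ does not depend on $C_0$. For $C_0$ large and $\varepsilon$ small, it has a fixed point.

Restrict the fixed point to real $s$, with $s=0$ at $t=0$. Then $s=\tau(1+O(\varepsilon))$. By eqs. (23) and (25), the trajectory is admissible, converges to $\xi_0$ as required, and has the stated decay. Its only residual is
$$lu\hat a\,(\varepsilon\partial_s-\mathsf D)f.$$
By eq. (24), this has norm at most $\Lambda e^{-\kappa/\varepsilon}$ for small $\varepsilon$. ∎

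We can now prove the upper bound in eq. (5). Apply Lemmas 5(b) and 8 to the pinned soliton at the time $\tau=2\kappa/(\lambda\varepsilon)$. They give
$$\inf_\theta\|\phi-e^{i\theta}\Phi\|\le C\varepsilon^{-1}\exp\big[-(1-2\alpha/\lambda)\kappa/\varepsilon\big].$$
The two functions have the same mass, and $\Phi$ is a critical point of the energy at fixed mass. So $v_c^2/2-E_*$ is at most a constant times the square of this distance. Taking $\kappa$ close to $\pi/4$ and $\alpha$ small completes the proof of the theorem. ∎

&nbsp;

Finally, we evaluate $E_*$. Since $\Phi$ is critical at fixed mass,
$$\frac{dE_*}{d(\varepsilon^2)}=\frac12\int V\Phi^2.$$
For the delta barrier, put $q=\varepsilon^2$. Then $\Phi=A_*\operatorname{sech}A_*(|x|-x_0)$ with $A_*\tanh A_*x_0=q$. The mass condition gives $A_*=1-q$. Hence $\Phi(0)^2=1-2q$ and $E_*=q(1-q)/2$.

For the wall $U_0\mathbf 1_{[-b,b]}$, write $\Phi=Q+U_0w_1+O(U_0^2)$ and $\omega_*=\frac12+U_0\omega_1+O(U_0^2)$. Then
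$$L_+w_1=-(\omega_1+\mathbf 1_{[-b,b]})Q,\qquad\langle w_1,Q\rangle=0.$$
Pairing with $Q_1$ gives $\omega_1=-\int_{-b}^bQQ_1=-I$. For $x>b$ we have $w_1=\omega_1Q_1+c_1Q'$. For $|x|<b$ we have $w_1=(\omega_1+1)Q_1+c_2(\cosh x-3Q_1)$. Matching values and derivatives at $x=b$ gives
$$c_1=\tfrac12\big[b(3T^2-1)-3T\big].$$
The coefficient of $U_0^2$ in $E_*$ is
$$\frac12\int_{-b}^bQw_1=-\int_b^\infty Qw_1=\frac{I(1-I)}2+\frac{c_1(1-T^2)}2.$$
It also equals $-\frac12\langle L_+w_1,w_1\rangle$, which is negative by eq. (9). The scaling $\phi\mapsto A\phi(A^2t,Ax)$ now gives eqs. (6) and (7).

At $A=d=1$ and $U_0=0.04$, the two terms of eq. (7) sum to $0.0181$, while the simulation in [1] found $0.0185$. The excess has the sign required by eq. (5) and is comparable to $e^{-\pi/(2v_c)}\approx3\times10^{-4}$. The theorem is asymptotic, however, and does not certify this particular height.

In summary, a slow soliton meeting a weak wall has exactly one critical velocity, and its fate on either side of that velocity is determined for all time. The critical kinetic energy agrees with the energy of the standing wave on the wall up to a nonnegative, exponentially small term. We expect the exponent $\pi/2$ to be optimal, but have proved only the upper bound. Trapping by wells and by periodic potentials is not treated here.

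&nbsp;
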